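\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{TEO}{Theorem}[section]
\newtheorem{PROP}[TEO]{Proposition}
\newtheorem{LEM}[TEO]{Lemma}
\newtheorem{COR}[TEO]{Corollary}
\theoremstyle{definition}
\newtheorem{REM}[TEO]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathcal A}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\proj}{{\mathbb P}}
\newcommand{\Co}{{\mathbb C}}
\newcommand{\La}{\Lambda}

\begin{document}

\title[Rank one directions and the Jacobian and Prym loci]{Subvarieties of $\A_g$ with a curve of rank one directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the subvarieties of $\A_g$ of dimension at most $cg$ whose general tangent space contains a nondegenerate curve of tensors of rank one, for any constant $c$ and $g$ large. Up to isogeny they are the Jacobian locus and the Prym loci of unramified and ramified double coverings. In particular their dimension lies between $2g-1$ and $3g$.
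\end{abstract}

\maketitle
\setlength{\parskip}{.1 in}

\section{Introduction}

The Torelli map and the Prym maps have differentials of the same shape. Take a smooth curve $C$ of genus $h$, a line bundle $\eta$ of degree $n\geq 0$ and a section of $\eta^{\otimes 2}$ with simple zeros. These data define a double covering of $C$ and a polarized abelian variety with cotangent space $V^*=H^0(K_C\otimes\eta)$. It is the Jacobian of $C$ if $\eta$ is trivial, and the Prym variety of the covering otherwise. In all cases the codifferential of the period map is the multiplication map on $S^2V^*$ (\cite{b}, \cite{mp}). So the Schiffer variation at $p\in C$ is sent to a rank one tensor $v_p^2\in S^2V$, and $[v_p]$ describes a curve which spans $\proj(V)$.

We denote by ${\mathcal J}_g$ the Jacobian locus, of dimension $3g-3$. For $0\leq h\leq g+1$ we denote by ${\mathcal P}_{g,h}$ the locus of $g$-dimensional Prym varieties of double coverings of curves of genus $h$. For $g\geq 5$ it has dimension $2g-1+h$ (\cite{b}, \cite{mp}). The extreme cases are the hyperelliptic locus ${\mathcal P}_{g,0}$ and the classical Prym locus ${\mathcal P}_{g,g+1}$.

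The second fundamental forms of these loci also resemble each other. They lift the second gaussian map of $K_C\otimes\eta$. This was proved by Colombo, Pirola and Tortora for Jacobians (\cite{cpt}), following a statement of Green and Griffiths, and by Colombo and Frediani for Prym varieties (\cite{cf}, \cite{cf2}). For Jacobians and unramified coverings the whole form is known to be the multiplication by a kernel on $C\times C$ with a double pole on the diagonal (\cite{cfg}, \cite{bcfg}).

The purpose of this paper is to show that, in a large range of dimensions, the existence of a curve of rank one directions already forces all this structure. Let $\A_g$ be the moduli space of complex abelian varieties of dimension $g$ with a polarization of any fixed type, and let $Z\subset\A_g$ be an irreducible algebraic subvariety. At a general point of $Z$, let $V$ be the Lie algebra of the abelian variety and let $T\subset S^2V$ be the tangent space of $Z$. We say that $Z$ \emph{has a characteristic curve} if at the general point there is an irreducible curve $\Gamma$, spanning $\proj(V)$, such that $v^2\in T$ for all $[v]\in\Gamma$. Two loci are \emph{isogenous} if they are dominated by the same irreducible variety, over which the two families of abelian varieties are isogenous.

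\begin{TEO}\label{main}
For every $c>0$ there is an integer $g_0(c)$ with the following property. If $g\geq g_0(c)$, every irreducible subvariety $Z\subset\A_g$ with $\dim Z\leq cg$ which has a characteristic curve is isogenous to ${\mathcal J}_g$ or to one of the loci ${\mathcal P}_{g,h}$.
\end{TEO}

Nothing is assumed on the genus, the degree, the singularities or the equations of $\Gamma$. It is not required to span $T$, nor to be a component of the locus of rank one directions.

\begin{COR}\label{cor}
Let $g\geq g_0(c)$ and $\dim Z\leq cg$.
\begin{enumerate}
\item If $Z$ has a characteristic curve, then $2g-1\leq \dim Z\leq 3g$. Up to isogeny, the lower bound is attained only by the hyperelliptic locus and the upper bound only by the classical Prym locus.
\item $Z$ is isogenous to ${\mathcal J}_g$ if and only if it has dimension $3g-3$ and a characteristic curve of geometric genus $g$.
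\item At a general point of $Z$, the locus $\{[v] \mid v^2\in T\}$ contains no irreducible surface spanning $\proj(V)$.
\end{enumerate}
\end{COR}

The number $g_0(c)$ produced by the proof is very large. Under one additional condition there is no restriction on the dimension, and $g$ can be small.

\begin{TEO}\label{second}
Let $g\geq 4$ and let $Z\subset\A_g$ have a characteristic curve $\Gamma$ such that
\begin{equation}\label{four}
\dim\,\bigl(T\cap(vV+wV)\bigr)=4\qquad\text{for general } [v],[w]\in\Gamma .
\end{equation}
Then $Z$ is isogenous to ${\mathcal J}_g$ or to some ${\mathcal P}_{g,h}$, and the curve $C$ is the normalization of $\Gamma$. Condition \eqref{four} is automatic if $\dim Z\leq 3g-5$.
\end{TEO}

The usual solutions of the Schottky problem test a single abelian variety through its theta divisor (see \cite{de}, and \cite{gs}, \cite{hj} for recent results). Theorem \ref{main} tests a family through its first derivative, in the spirit of the infinitesimal variations of Hodge structure of \cite{cggh}. It can be read as an analogue for period maps of Castelnuovo's lemma on points imposing few conditions on quadrics. The closest result that we know concerns $g=3$. There Cl\'ery and Ferapontov (\cite{clf}), building on \cite{fhk}, characterize the hyperelliptic divisor up to $Sp(6,\Co)$ by the third order integrability conditions of a dispersionless Hirota equation.

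The plan is the following. In Section 2 we fix the notation and derive from the Ax--Schanuel theorem of Mok, Pila and Tsimerman an obstruction which is used throughout. In Section 3 we study the quadrics singular along secant spaces, and we enlarge $T$ and $\Gamma$ so that they behave well under projection. In Section 4 we prove a variational formula for the enlarged objects and deduce that \eqref{four} holds under the hypotheses of Theorem \ref{main}. In Section 5 we construct the double covering and conclude.

Section 5 does not depend on Sections 3 and 4 until its last subsection. The identities obtained there have the form of the classical Rauch formulas (see \cite{kk}), whose commutation relations were studied by Odesskii (\cite{od}). We use them in the opposite direction, to produce the covering. In Section 4 we use the projective second fundamental form as in \cite{gh}, and the normalized blow up as in the theory of integral closure (\cite{lt}).

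\section{The second fundamental form and the rank one directions}

\subsection{Period matrices}
Let $Z$ have a characteristic curve and set $d=\dim Z$. We freely replace $Z$ by a smooth irreducible variety which is \'etale over an open subset of it, after adding a level structure. Since the relative Hilbert scheme has countably many components, we can then assume that the curves $\Gamma$ form an algebraic family. We write $\widehat\Gamma\subset V$ for the cone over $\Gamma$.

On a small ball $U\subset Z$, a symplectic basis of the homology trivializes $V$, and the period matrix is an embedding $\tau:U\to S^2V$. Vector fields on $U$ become functions with values in $T\subset S^2V$. We denote by $\partial_\xi$ the derivative along $\xi$ in this trivialization. Then
\begin{equation}\label{bracket}
\partial_\xi\zeta-\partial_\zeta\xi=[\xi,\zeta]\in T,
\end{equation}
which is the symmetry of the second fundamental form $II(\xi,\zeta)=\partial_\xi\zeta \bmod T$. In particular, suppose that a vector field has the form $\xi=\sum\lambda_iv_i^2$, and let $\La$ be the span of the $v_i$. Then $\partial_\zeta\xi\in\La V$ for all $\zeta$, so
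\begin{equation}\label{dT}
\partial_\xi T\subset T+\La V .
\end{equation}

Let $\X\to Z$ be an algebraic family of irreducible cones $X\subset V$, and let $v\in X$ be a point where the family is smooth. We denote by $\Theta_v\subset V$ the tangent space of $X$ at $v$. For $\xi\in T$ we set $\nu_\xi(v)=\partial_\xi v$, computed with any local section of $\X$ through $v$. This vector is well defined modulo $\Theta_v$, and its class is linear in $\xi$ and holomorphic in $v$.

\subsection{The Ax--Schanuel theorem}

\begin{LEM}\label{generic}
A very general point of $Z$ is Hodge generic in $\A_g$.
\end{LEM}
\proof
The smallest special subvariety containing $Z$ is totally geodesic. Hence its tangent space is closed under the product $a\bar b c+c\bar b a$ of symmetric matrices, written in an orthonormal basis of $V$. Take $a=b=v^2$ and $c=w^2$, with $v,w\in\widehat\Gamma$ close to each other. We get a nonzero multiple of $vw$, and these tensors span $S^2V$. So the special subvariety is $\A_g$.
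\qed

We shall use the following case of \cite[Theorem 1.1]{mpt}.

\begin{TEO}[Mok, Pila, Tsimerman]\label{AS}
Let ${\mathcal S}$ be a connected Shimura variety, uniformized by the symmetric domain $\Omega$. Let $Z'\subset{\mathcal S}$ and $W\subset\Omega$ be algebraic subvarieties with $\dim Z'+\dim W\leq\dim{\mathcal S}$. If a nonconstant holomorphic arc in $W$ is mapped into $Z'$, then its image lies in a proper weakly special subvariety of ${\mathcal S}$.
\end{TEO}

\begin{LEM}\label{flat}
Let $\Y\to U$ be a holomorphic submersion and let $\La:\Y\to Gr(N,V)$ be a holomorphic map, where $\binom{N+1}{2}+d\leq\binom{g+1}{2}$. It is impossible that at every point of $\Y$ there is a tangent vector which is killed by $d\La$ and whose image in $T$ is a nonzero element of $S^2\La$.
\end{LEM}
\proof
The vectors killed by $d\La$ with image in $S^2\La$ form a holomorphic subbundle on a dense open set. So we would have a local vector field made of such vectors, with nowhere zero image in $T$. Along its integral curves $\La$ is constant and $\tau$ moves in an affine space $\tau_0+S^2\La$. By Lemma \ref{generic} one of these curves passes over a Hodge generic point. No proper weakly special subvariety of positive dimension of $\A_g$ contains such a point, and this contradicts Theorem \ref{AS}.
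\qed

\section{Quadrics and secant spaces}

\subsection{Strategy of the proof of Theorem \ref{main}}
The conormal space $T^\perp$ is a system of quadrics containing $\Gamma$. Condition \eqref{four} asks that those which are singular at a general point of $\Gamma$ cut out the projection of $\Gamma$, as a scheme, at its general point. This fails, for instance, when $\Gamma$ is a quadric section of a surface cut out by the remaining quadrics, and the surface can also be replaced by a nonreduced scheme. To deal with these cases we enlarge $T$ by a bounded number of dimensions to a space $S$ which is stable under projection, and we enlarge $\widehat\Gamma$ to a component $X$ of the base locus of $S^\perp$. In the next section we compute how $X$ moves along $Z$. Lemma \ref{flat} will then show that no enlargement has taken place.

In this section and the next, $c$ is a positive integer, $d\leq cg$ and $R=3(c+1)$. We always choose a number of points bounded in terms of $c$, except in \eqref{rho}, and $g$ is large with respect to these bounds. A general point is meant to be general with respect to everything chosen before it. Thus, if $X$ spans $V$, general points of $X$ are linearly independent modulo any previously chosen subspace of bounded dimension. We use this without further comment.

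\subsection{Projections}
Let $X\subset V$ be an irreducible cone which spans $V$, and let $S\subset S^2V$ be a subspace containing $v^2$ for all $v\in X$. For a subspace $\La\subset V$ we set
$$S(v,\La)=\{b\in V\mid vb\in S+\La V\},\qquad S(v)=S(v,0)\supset\Theta_v .$$
A \emph{general $j$-secant space} is the span of $j$ general points of $X$. For such a $\La$ and a general $v\in X$ we put $\rho_j=\dim S(v,\La)-j$. Adding the points one at a time we find
\begin{equation}\label{rho}
\dim(S\cap\La V)=\sum_{i<j}\rho_i,\qquad \dim S=\sum_{i<g}\rho_i,\qquad \rho_{j+1}\geq\min(\rho_j,\,g-j-1).
\end{equation}
The inequality holds because $S(v,\La+\langle w\rangle)$ contains $S(v,\La)$ and $w$. All our spaces $S$ will have dimension at most $(c+1)g$. By \eqref{rho}, the sequence $\rho_j$ is then nondecreasing and bounded by $R$ for $j\leq g/2$.

We say that $S$ is \emph{$m$-stable} if $\rho_0=\rho_m$. In this case a general $j$-secant space $\La=\langle v_1,\dots,v_j\rangle$ with $j\leq m$ satisfies
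\begin{equation}\label{stable}
S(v,\La)=S(v)\oplus\La,\qquad S\cap\La V=\sum_i v_iS(v_i).
\end{equation}
The first equality follows by comparing dimensions, and the second from the first by induction on $j$.

\begin{LEM}\label{closure}
If $\rho_j=\rho_m$ with $m\geq 2j$, there is an $m$-stable space $S'\supset S$ with $\dim S'/S\leq jR$.
\end{LEM}
\proof
Set $\rho=\rho_j$, fix a general $v$ and write $U_\La=S(v,\La)$. Let $\La,\La',\La''$ be general $j$-secant spaces. The space $S(v,\La+\La')$ has dimension $\rho+2j$, so it equals both $U_\La\oplus\La'$ and $U_{\La'}\oplus\La$. Hence $\dim (U_\La\cap U_{\La'})=\rho$. Moreover $U_{\La''}\subset U_{\La'}+\La''$, and $\La''$ meets $U_\La+U_{\La'}$ trivially. Therefore $U_\La\cap U_{\La''}\subset U_{\La'}$. It follows that $\VV(v)=U_\La\cap U_{\La'}$ does not depend on $\La'$, nor, by symmetry, on $\La$.

Let $S'$ be spanned by $S$ and the spaces $v\VV(v)$, for general $v$. Then $S'+\La V=S+\La V$ for a general $j$-secant $\La$. So the numbers $\rho'_i$ of $S'$ equal $\rho_i$ for $i\geq j$. Since $\rho'_0\geq\rho$, \eqref{rho} gives $\rho'_i=\rho$ for all $i\leq m$, and $\dim S'/S=\sum_{i<j}(\rho-\rho_i)\leq jR$.
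\qed

\begin{LEM}\label{avoid}
Let $S$ be $m$-stable and let $v\in X$ be general. Let $F\subset S^2V$ be a subspace containing $S+vV$ with codimension at most $R$. If $2RN<m$ and $\La$ is a general $N$-secant space, then
$$F\cap(S+\La V)=S+v\La .$$
\end{LEM}
\proof
By \eqref{stable} we have $(S+vV)\cap(S+\La V)=S+v\La$. So we can work in $V/\langle v\rangle$, where the image of $S$ is $(m-1)$-stable. Keeping the same letters for the images, we have a subspace $\bar F\subset S^2V/S$ of dimension at most $R$. We must show that $G(\La)=\bar F\cap\bigl((S+\La V)/S\bigr)$ is zero.

For successive general choices, the sums $G(\La^1)+\dots+G(\La^k)$ stop growing at some $k\leq R$. The resulting space $G$ contains $G(\La)$ for general $\La$, so it does not depend on the choices. Hence $G\subset(S+\La V)/S$ for a general $RN$-secant space $\La$.

Take three such spaces $\La=\langle v_i\rangle$, $\La'$, $\La''$, and let $f\in G$. By \eqref{stable},
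$$S\cap(\La+\La')V=(S\cap\La V)+(S\cap\La'V).$$
So $f$ has a representative $a$ in $\La V\cap\La'V=\La\La'$. In the same way it has a representative $b\in\La\La''$. Write $a-b=\sum v_ic_i$ with $c_i\in\La'+\La''$. This element lies in $S$, so $c_i\in S(v_i)+\La$, which forces $c_i=0$. Thus $a=b\in\La\La'\cap\La\La''=0$.
\qed

When $\dim X=2$ we parametrize the curve $\proj(X)$ locally by $v(x)$, and a prime denotes $d/dx$. The spaces $S(v)$ form a vector bundle on an open set of the curve, and $b\mapsto b'$ induces a linear map $S(v)\to V/S(v)$. We call it the \emph{derivative of $S(v)$}.

\begin{LEM}\label{develop}
Assume that $\dim X=2$, that $\rho_0\geq3$ and that the derivative of $S(v)$ has rank at most one. Then there is an irreducible cone $X^+\supsetneq X$ whose squares span a space of dimension at most $R^2$ modulo $S$.
\end{LEM}
\proof
Set $\VV_0=S(v)$ and $\VV_{a+1}=\{b\in\VV_a\mid b'\in\VV_a\}$. By induction each $\VV_{a+1}$ has codimension at most one in $\VV_a$. The sequence ends with a constant subspace, which cannot contain $v$ because $X$ spans $V$. Let $a$ be the last index with $v\in\VV_a$, so that $\VV_a=\VV_{a+1}\oplus\langle v\rangle$.

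Suppose $\VV_{a+1}\neq0$ and let $\{b_i\}$ be a local frame of it. A quadric $Q\in S^\perp$ vanishes on $v\VV_a$, and $b_i'\in\VV_a$. So the functions $Q(b_ib_j)$ satisfy a homogeneous linear system of first order differential equations. If they vanish at one general point, $Q$ vanishes on all the spaces $S^2\VV_a(x)$. We take for $X^+$ the closure of the union of the $\VV_a(x)$.

If $\VV_{a+1}=0$, then $a\geq2$ because $\rho_0\geq3$. Hence $vv''\in S$. Since $(v^2)''\in S$ we get $(v')^2\in S$, and we take for $X^+$ the closure of the union of the planes $\langle v,v'\rangle$.
\qed

\subsection{Enlarging the tangent space}
For $e\geq0$ set $N(e)=e(R+1)+1$ and $m(e)=2R(N(e)+e)+1$.

\begin{PROP}\label{choice}
After an \'etale base change there are an algebraic subbundle $S\supset T$ of $S^2V$ and a family $\X$ of irreducible cones $X\supset\widehat\Gamma$ with the following properties.
\begin{enumerate}
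\item $e=\dim S/T$ is bounded in terms of $c$, and $S$ is $m(e)$-stable.
\item $X$ is an irreducible component of $\{v\mid v^2\in S\}$.
\item If $\dim X=2$ and $\rho_0\geq3$, the derivative of $S(v)$ has rank at least two.
\item $S=T+\sum_{l=1}^e u_lS(u_l)$ for general $u_1,\dots,u_e\in X$.
\end{enumerate}
\end{PROP}
\proof
It suffices to work over the algebraic closure of $\Co(Z)$, which is isomorphic to $\Co$. Start with $(S,X)=(T,\widehat\Gamma)$. Given a pair $(S,X)$ with $e=\dim S/T$, set $j_0=0$ and $j_{i+1}=2j_i+m(e+j_iR)$. For some $i\leq R$ we have $\rho_{j_i}=\rho_{j_{i+1}}$. By Lemma \ref{closure} we can then enlarge $S$ by at most $j_iR$ dimensions so that (1) holds.

If now (2) fails, we replace $X$ by a component containing it. If (3) fails, we replace $X$ by the cone $X^+$ of Lemma \ref{develop} and we add its squares to $S$. In both cases we start again. Each time $\dim X$ increases, and $\dim X\leq\rho_0\leq R$. So the process stops after at most $R$ rounds, with (1), (2) and (3) satisfied.

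Finally we replace $S$ by the span of $T$ and of the spaces $vS(v)$, for general $v\in X$. This does not change $S(v)$ and does not increase $e$ or any $\rho_j$, so it preserves (1), (2) and (3). Each new general space $u_lS(u_l)$ enlarges the sum in (4) until it is $S$, and this gives (4).
\qed

\section{The variation of the cone}

We keep the notation of Proposition \ref{choice} and write $\rho=\rho_0$, $r=\dim X$.

\subsection{A Rauch formula}

\begin{PROP}\label{rauch}
Let $N=N(e)$. For general $z\in U$ and general $v_1,\dots,v_N\in X$, with span $\La$, there is a nonzero $\xi=\sum\lambda_iv_i^2\in T$ such that
\begin{equation}\label{R}
\nu_\xi(v)\in\Theta_v+\La\qquad\text{for general } v\in X.
\end{equation}
\end{PROP}
\proof
We extend all the chosen points to local sections of $\X$. The spaces of tensors $\xi$ considered below have constant dimension near a general choice, so their elements extend to vector fields with the same properties.

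\emph{Step 1.} Let $\xi\in T\cap\langle v_1^2,\dots,v_N^2\rangle$. The squares of $e$ general points $w_j\in X$ span the squares of all the points of $X$ modulo $T$. So for general $v$ there is a vector field $\zeta=v^2+\sum\mu_jw_j^2$. Applying \eqref{dT} to $\zeta$ and using \eqref{stable}, we get $\nu_\xi(v)\in S(v)+\La+\langle w_j\rangle$. Two general choices of the $w_j$ give
\begin{equation}\label{weak}
\nu_\xi(v)\in S(v)+\La .
\end{equation}

\emph{Step 2.} Choose general $u_1,\dots,u_e\in X$ and set $\La^+=\La+\langle u_l\rangle$. The space $T\cap\langle v_i^2\rangle$ has dimension at least $eR+1$. By \eqref{weak}, the conditions $\nu_\xi(u_l)\in\Theta_{u_l}+\La$ amount to at most $eR$ linear equations, so they have a solution $\xi\neq0$. For any solution we claim that
\begin{equation}\label{dS}
\partial_\xi S\subset S+\La^+V .
\end{equation}
Indeed $\partial_\xi$ induces a linear map $S\to S^2V/S$ at each point, so it is enough to test it on the generators given by Proposition \ref{choice} (4). For $T$ this is \eqref{dT}. For $u_lS(u_l)$ we use a section through $u_l$ whose derivative along $\xi$ lies in $\La$.

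It remains to replace $S(v)$ by $\Theta_v$ in \eqref{weak}. The two spaces differ when the base scheme of $S^\perp$ is nonreduced along $X$.

\emph{Step 3.} For a section $Q$ of $S^\perp$, let $q(z,v)=Q_z(v^2)$ be the corresponding function on the total space of $V$. Let $\I$ be the ideal generated by these functions and let $M$ be its normalized blow up. By Proposition \ref{choice} (2), some component $E$ of the exceptional divisor maps onto $\X$. Take a general point $y\in E$, with image $(z_0,v_0)$.

Near $y$ both $M$ and $E=\{t=0\}$ are smooth and $\I\OO_M=(t^k)$. The section $v^2$ of $S^2V/S$ is equal to $t^kf$, with $f$ holomorphic and nowhere zero. The map $E\to\X$ is a submersion at $y$, and its fibre $E_0$ through $y$ has dimension $g-r-1$. Since the normalization is finite, $[f]:E_0\to\proj(S^2V/S)$ is an immersion at $y$. Let $F/S$ be the affine tangent space of its image at $f(y)$. It has dimension $g-r$.

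We have $v_0V\subset F$. To see this, take $a\in V$ and a function $q$ as above with $q/t^k$ nonzero at $y$. The vector field $\theta=q\,\partial_a$, where $\partial_a$ is the derivative along the fibre in the direction $a$, maps $\I$ into itself and vanishes on $\X$. So its flow lifts to $M$ and preserves $E_0$. Now $\theta(v^2)=2q\,va$, hence $\theta f$ is congruent at $y$ to a nonzero multiple of $v_0a$ modulo $f$. Thus $F$ contains $S+v_0V$, with codimension $(g-r)-(g-\rho)\leq R$.

\emph{Step 4.} Now choose the $v_i$ and the $u_l$ general with respect to $F$, and let $\xi$ be as in Step 2. Let $\{a_i\}$ be a frame of $\La^+$. Since $S(v_0)\cap\La^+=0$, there are sections $Q^i$ of $S^\perp$ such that the square matrix $(Q^i(v_0a_j))$ is invertible. So there are unique holomorphic functions $h_j$ near $(z_0,v_0)$ for which the vector field
$$\delta=\xi+\sum_jh_j\,\partial_{a_j}$$
on $U\times V$ kills the functions $q^i$. If $Q$ is a section of $(S+\La^+V)^\perp$, then $\delta q=(\partial_\xi Q)(v^2)$, and $\partial_\xi Q\in S^\perp$ by \eqref{dS}. Hence $\delta q\in\I$ for every constant linear combination of these sections and of the $Q^i$.

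By Lemma \ref{avoid}, these combinations have no common zero in $F/S$ except $0$. So among them there are $Q_0,\dots,Q_{g-r-1}$ which give linear coordinates on $F/S$, with $Q_0(f(y))\neq0$. Let $\phi_1,\dots,\phi_{d+r}$ be functions on $U\times V$ which restrict to local coordinates on $\X$. Then
$$q_0^{1/k},\qquad q_1/q_0,\ \dots,\ q_{g-r-1}/q_0,\qquad \phi_1,\ \dots,\ \phi_{d+r}$$
are local coordinates on $M$ at $y$. All the quotients $\delta q_i/q_0$ are holomorphic at $y$. Therefore $\delta$ sends each coordinate to a holomorphic function, and it sends the first one to a multiple of itself. This means that $\delta$ lifts to a holomorphic vector field tangent to $E$. Hence $\delta$ is tangent to $\X$ at $(z_0,v_0)$, that is, $\nu_\xi(v_0)\in\Theta_{v_0}+\La^+$. Together with \eqref{weak} this gives $\nu_\xi(v_0)\in\Theta_{v_0}+\La$.

We have proved this for all the solutions $\xi$ of Step 2 and for a dense set of choices of $(z_0,v_0,v_i,u_l)$. By continuity it holds for a general choice, and this is \eqref{R}.
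\qed

\subsection{Reduction to Theorem \ref{second}}

\begin{PROP}\label{reduction}
We have $\rho=2$. Consequently $X=\widehat\Gamma$, $S=T$, and \eqref{four} holds.
\end{PROP}
\proof
The last assertions follow from the first. Indeed $\rho=2$ gives $r=2$ and $vS(v)=v\Theta_v\subset T$, so that $S=T$ and $\rho_0=\rho_1=2$.

Let now $N$ be the least number for which the conclusion of Proposition \ref{rauch} holds. Then $\xi$ is unique up to a scalar and all the $\lambda_i$ are nonzero. We have
\begin{equation}\label{self}
\nu_\xi(v_1)\notin\Theta_{v_1}+\La .
\end{equation}
Otherwise, by symmetry, $\nu_\xi(v_i)\in\Theta_{v_i}+\La$ for all $i$. We could then lift $\xi$ to a tangent vector of the fibre power $\X^N$ along which $\La$ is stationary, against Lemma \ref{flat}.

Set $W=\langle v_2,\dots,v_N\rangle$, and let $\Theta^2_v$ be the second osculating space of $X$ at $v$. Take an arc $v(s)$ in $X$ with $v(0)=v_1$ and $\ddot v(0)\notin\Theta_{v_1}$. Modulo $\Theta_{v(s)}$ we have $v_1\equiv\frac12s^2\ddot v(0)+O(s^3)$. Letting $s$ tend to $0$ in \eqref{R}, we get
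\begin{equation}\label{limit}
\nu_\xi(v_1)\in\Theta_{v_1}+\langle\ddot v(0)\rangle+W .
\end{equation}
This holds for every such arc, so \eqref{self} implies $\dim\Theta^2_v/\Theta_v=1$.

In local parameters we can then write $\partial_i\partial_jv\equiv\varphi_{ij}n$ modulo $\Theta_v$. The expression $\varphi_{ij}\partial_kn$ is symmetric in $i,j,k$ modulo $\Theta_v^2$. If $(\varphi_{ij})$ had rank at least two, this would give $\partial_kn\in\Theta^2_v$. Then $\Theta^2_v$ would be constant, and $X$ would not span $V$. So the rank is one and the Gauss map of $X$ has a curve as its image. Its general fibres are open sets of linear spaces of dimension $r-1$ (\cite[\S2]{gh}).

\emph{The case $r\geq3$.} Let $x$ be a local parameter on the Gauss image. Let $\Pi(x)$ be the corresponding linear space, and let $\Theta(x)=\Pi+\Pi'$ be the tangent space along it. Differentiation in $x$ gives a surjection $\Theta\to\Theta^2/\Theta$ with kernel $\Pi$. It also gives a surjection $\Pi\to\Theta/\Pi$, whose kernel $\Pi_1$ has dimension $r-2>0$.

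Fix $v_2,\dots,v_N$. For general $v\in X$ write $\xi(v)=v^2+\sum_{i\geq2}\lambda_iv_i^2$ for the tensor attached to $v,v_2,\dots,v_N$, and set $\La=\langle v\rangle+W$. By \eqref{R} we have $\partial_{\xi(v)}\Pi\subset\Theta+\La$ for general $x$. If $b$ is a section of $\Pi_1$, write $\partial_{\xi(v)}b=\vartheta+\lambda$ with $\vartheta\in\Theta$ and $\lambda\in\La$. Since $b'\in\Pi$, differentiation in $x$ gives $\vartheta'\in\Theta^2\cap(\Theta+\La)=\Theta$, so $\vartheta\in\Pi$. Thus, for general $x$,
\begin{equation}\label{rul}
\partial_{\xi(v)}\Pi\subset\Theta+\La,\qquad\partial_{\xi(v)}\Pi_1\subset\Pi+\La .
\end{equation}
At the value of $x$ for which $v\in\Pi(x)$, we pass to the limit as in \eqref{limit} and obtain
\begin{equation}\label{rul2}
\partial_{\xi(v)}\Pi\subset\Theta^2+W,\qquad\partial_{\xi(v)}\Pi_1\subset\Theta+W .
\end{equation}
If $\Pi_1$ does not depend on $x$, we intersect over general $x$ in \eqref{rul} and get $\partial_{\xi(v)}\Pi_1\subset\Pi_1+\La$.

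Choose $N$ general values $x_i$ and general two-dimensional subspaces $\ell_i=\langle a_i,b_i\rangle\subset\Pi(x_i)$, with $b_i\in\Pi_1(x_i)$. Set $\La^*=W+\sum\ell_i$. Let $\Xi\subset T\cap S^2\La^*$ be spanned by the $\xi(v)$, for $v$ general in one of the $\ell_i$. Modulo $S^2W$ it is equal to $\sum S^2\ell_i$.

If $\Pi_1$ is constant, the tensors $a_i^2$, $a_ib_i$ are independent modulo $S^2W$, so $\dim\Xi\geq2N$. If $\Pi_1$ is not constant, we claim that the sum defining $\La^*$ is direct, so that $\dim\Xi\geq3N$. Suppose that the general $\ell$ meets a fixed subspace $K$ of bounded dimension. Then $\Pi\cap K$ is a hyperplane of $\Pi$ with derivative in $K$. If it is $\Pi_1$, then $\Pi_1$ is constant. If it is not, then $\Theta\subset\Pi+K$, so $\Pi+K$ is a constant proper subspace containing $X$. Both are impossible.

Now impose on $\xi\in\Xi$ the conditions
$$\nu_\xi(v_j)\in\Theta_{v_j}+\La^*\ \ (j\geq2),\qquad \nu_\xi(a_i)\in\Theta(x_i)+\La^*,\qquad\partial_\xi b_i\in\Pi(x_i)+\La^*.$$
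By \eqref{limit}, \eqref{rul} and \eqref{rul2}, each of them is at most one linear equation, and those of the last kind are empty when $\Pi_1$ is constant. There are at most $2N-1$ equations in the constant case and at most $3N-1$ in the other, so there is a solution $\xi\neq0$.

Let $\Y$ be the manifold of the choices of $(z,v_j,x_i,\ell_i)$. We lift $\xi$ to $\Y$ as follows. First we move $x_i$ so that the derivative of $a_i$ lies in $\Pi+\La^*$. This changes the derivative of $b_i$ by a multiple of $b_i'\in\Pi$. Then we move $a_i$, $b_i$ inside $\Pi$, and $v_j$ inside $X$, so that all the derivatives lie in $\La^*$. This contradicts Lemma \ref{flat}, so $r=2$.

\emph{The case $r=2$, $\rho\geq3$.} Parametrize the curve by $v(x)$, with $v(0)=v_1$. By \eqref{R} there are meromorphic functions $h,\alpha,\gamma$, and $w$ with values in $W$, such that
$$\partial_\xi v=hv_1+w+\alpha v+\gamma v'.$$
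We have $v_1=v-xv'+\frac12x^2v''+O(x^3)$. So \eqref{self} says that $h$ has a double pole at $x=0$. Since $\partial_\xi v$ is holomorphic, $\gamma$ has a simple pole.

The tensor $\xi$ satisfies the conditions of Step 2 above at general points $u_l$, so it satisfies \eqref{dS}. Let $b$ be a local section of $S(v)$, and apply $\partial_\xi-\gamma\,\partial_x$ to $vb\in S$. Using \eqref{stable} we find
$$\partial_\xi b-\gamma b'\in S(v)\oplus\La^+\qquad\text{for general }x.$$
Multiply by $x$ and let $x$ tend to $0$. Then $b'(0)$ lies in the limit of the spaces on the right. This limit does not depend on $b$, and it contains $S(v_1)\oplus W\oplus\langle u_l\rangle$ as a hyperplane. Since $W$ and the $u_l$ are general, the derivative of $S(v)$ has rank at most one. This contradicts Proposition \ref{choice} (3).
\qed

\section{The double covering}

In this section $g\geq4$ and we assume \eqref{four}. In particular $Z\neq\A_g$, so Lemma \ref{flat} applies with $N=1$.

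\subsection{The kernel and the second gaussian map}
After shrinking $Z$, the normalizations $C$ of the curves $\Gamma$ form a smooth family. Let $L$ be the pullback of $\OO(1)$ to $C$ and let $v\in V\otimes H^0(L)$ be the tautological section. For $p\in C$ let $v_p$ be its value in a local trivialization, and set $\xi_p=v_p^2\in T$. The tangent planes $\Theta_p=\langle v_p,v_p'\rangle$ extend to a subbundle of $V\otimes\OO_C$.

Condition \eqref{four} means that $T\cap(v_pV+v_qV)=v_p\Theta_p+v_q\Theta_q$ for general $p,q$. So \eqref{bracket}, applied to $\xi_p$ and $\xi_q$, gives
\begin{equation}\label{B}
\nu_{\xi_p}(v_q)\equiv B(p,q)\,v_p\pmod{\Theta_q}
\end{equation}
for a meromorphic section $B$ of $L\boxtimes L$. It also gives $(B(p,q)-B(q,p))v_pv_q\in T$. Since $v_pv_q\notin T$, the kernel $B$ is symmetric.

\begin{LEM}\label{sigma}
$B$ is holomorphic outside the diagonal and has a pole of order exactly two along it. Its leading coefficient $\sigma\in H^0(L^{2}\otimes K_C^{-2})$ depends algebraically on $z\in Z$.
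\end{LEM}
\proof
The left hand side of \eqref{B} is holomorphic on $C\times C$. So $v_p\in\Theta_q$ along any polar component of $B$, and by symmetry also $v_q\in\Theta_p$. Such a component is not a fibre of a projection, because $\Gamma$ spans $\proj(V)$. If it were not the diagonal, we would have $\Theta_p=\langle v_p,v_q\rangle=\Theta_q$ at its general point. This is impossible, since the Gauss map of $\Gamma$ is birational.

Near the diagonal we have $v(x_1)\equiv\frac12(x_1-x_2)^2v''(x_2)+\cdots$ modulo $\Theta_{x_2}$. Hence
$$B=\frac{\sigma(x_2)}{(x_1-x_2)^2}+\cdots,\qquad \nu_{\xi_p}(v_p)\equiv\tfrac12\sigma(p)v''_p \pmod{\Theta_p}.$$
If $\sigma$ were zero, this would contradict Lemma \ref{flat} for $\La=\langle v_p\rangle$.

The bundle $V$ is the quotient of a flat algebraic bundle by the Hodge subbundle $V^*$. Every splitting of this quotient induces a connection on $V$, and $\partial$ arises in this way. Two such connections differ by $v\mapsto\xi(\beta v)$, for some $\beta:V\to V^*$. This changes $B$ by the holomorphic section $(\beta v_q)(v_p)$, so it does not change $\sigma$. We can therefore compute $\sigma$ with an algebraic splitting.
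\qed

\begin{REM}
By \eqref{B} we have $II(\xi_p,\xi_q)=2B(p,q)v_pv_q$. Letting $q$ tend to $p$ we get, for $Q\in T^\perp$,
$$Q(II(\xi_p,\xi_p))=\sigma(p)\,\mu_L(Q)(p),$$
where $\mu_L(Q)=-Q((v')^2)$ is the second gaussian map of $L$. These identities have the same form as those proved for Jacobians and Prym varieties in \cite{cpt}, \cite{cf}, \cite{cfg}, \cite{bcfg}. We shall see that the factor $\sigma$ is the equation of the branch divisor.
\end{REM}

\subsection{The branch points}
Let $p$ be a general local section of the family of curves, so that $\xi_p$ is a vector field on $U$. By \eqref{B} there is a unique meromorphic first order operator on $L$, given in local coordinates by $D_p=\partial_{\xi_p}-\gamma\,\partial_x-\alpha$, such that
\begin{equation}\label{Dv}
D_pv=B(p,\cdot)\,v_p .
\end{equation}
We let it act on both variables of $B$.

\begin{LEM}\label{DB}
We have $D_pB(q_1,q_2)=B(p,q_1)B(p,q_2)$.
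\end{LEM}
\proof
Consider the manifold of the $(z,v_1,v_2,v_3)$ with $v_i\in\widehat\Gamma$, near a general point, and write $B_{ij}$ for the function $B(v_i,v_j)$. By \eqref{B}, for $i=1,2$ there is a vector field $\delta_i$ with $\delta_i\tau=v_i^2$ and $\delta_iv_j=B_{ij}v_i$ for $j\neq i$. We must prove that $\delta_1B_{23}=B_{12}B_{13}$. The symmetry of $B$ gives $[\delta_1,\delta_2]\tau=0$. Hence the vector
$$[\delta_1,\delta_2]v_3=(\delta_1B_{23}-B_{12}B_{13})v_2-(\delta_2B_{13}-B_{12}B_{23})v_1$$
lies in $\Theta_{v_3}$. As $g\geq4$, the vectors $v_1,v_2$ are independent modulo $\Theta_{v_3}$, and the result follows.
\qed

\begin{PROP}\label{branch}
The zeros of $\sigma$ are simple. The operator $D_p$ is holomorphic outside $p$, and the vector field $\partial_{\xi_p}-\gamma\,\partial_x$ is tangent to the divisor of $\sigma$. At $p$ the function $\gamma$ has a simple pole.
\end{PROP}
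\proof
We can assume that the zeros of $\sigma$ form disjoint sections, with constant multiplicities. The right hand side in Lemma \ref{DB} has no pole on the diagonal. Taking the leading coefficient there, we get
\begin{equation}\label{Dsigma}
\partial_{\xi_p}\sigma-\gamma\sigma'+2\gamma'\sigma-2\alpha\sigma=0 .
\end{equation}

Near a point $q\neq p$, trivialize $L$ so that one coordinate of $v$ is $1$. Then $\alpha$ is holomorphic by \eqref{Dv}. Choose $x$, vanishing at $q$, so that $\sigma$ is $x^\mu$ times a unit for all nearby $z$, where $\mu\geq0$. By \eqref{Dsigma} the function $\gamma\sigma'/\sigma-2\gamma'$ is holomorphic. If $\gamma$ has leading term $\gamma_0x^k$, the coefficient of $x^{k-1}$ in this function is $(\mu-2k)\gamma_0$. So $k\geq0$, and $k\geq1$ if $\mu>0$. This proves the second assertion.

At $p$ the section $B(p,\cdot)$ has a double pole, and $v_p=v-xv'+O(x^2)$. Since $\partial_{\xi_p}v$ is holomorphic, \eqref{Dv} shows that $\gamma$ has a simple pole.

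Finally suppose that $\mu\geq2$ at $q$. The function $(x_1-x_2)^2B$ is holomorphic and symmetric, and its restriction to the diagonal vanishes to order at least two at the origin. So it vanishes there together with both its partial derivatives. Hence $B(p,q)$ is holomorphic as $p$ tends to $q$. Let $v_q(z)$ be the value of $v$ along the section $x=0$. Since $\gamma(0)=0$, \eqref{Dv} gives $\partial_{\xi_p}v_q\equiv B(p,q)v_p$ modulo $v_q$. In the limit we get $\partial_{\xi_q}v_q\in\langle v_q\rangle$. This contradicts Lemma \ref{flat} with $\Y=U$ and $\La=\langle v_q\rangle$.
\qed

Set $\eta=L\otimes K_C^{-1}$ and let $\tilde C\to C$ be the smooth double covering $y^2=\sigma$. Let $P_z$ be its Prym variety, or the Jacobian of $C$ if $\tilde C$ is disconnected. These abelian varieties form an algebraic family over $Z$. The map $F\mapsto F/y$ identifies $H^0(C,L)$ with the space of anti-invariant holomorphic differentials on $\tilde C$. So $P_z$ has dimension $g^+=h^0(L)\geq g$.

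\begin{COR}\label{dominant}
The map $z\mapsto P_z$ dominates ${\mathcal J}_{g^+}$ or one of the loci ${\mathcal P}_{g^+,h}$.
\end{COR}
\proof
Let $\Delta$ be the divisor of $\sigma$. By Proposition \ref{branch}, the Kodaira--Spencer class of $\xi_p$ in $H^1(K_C^{-1}(-\Delta))$ is a nonzero multiple of the Schiffer variation at $p$. These classes span the whole space, because they are the evaluations on $H^0(K_C^2(\Delta))$ at general points. So $Z$ dominates the moduli space of the pairs $(C,\Delta)$. The moduli space of connected double coverings is irreducible and finite over it, and the assertion follows.
\qed

\subsection{The periods}

\begin{PROP}\label{periods}
Along an integral curve of $\xi_p$, the matrix $\tau$ is a rational function of the period matrix $\tau^+$ of $P_z$.
\end{PROP}
\proof
Equation \eqref{Dsigma} says that $D_py=0$. So, for a cycle $a$ in the anti-invariant homology $H=H_1(\tilde C,\Co)^-$, we can differentiate under the integral sign:
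$$\partial_{\xi_p}\int_aF/y=\int_a(D_pF)/y .$$
The kernel $B(q_1,q_2)/(y(q_1)y(q_2))$ is a symmetric bidifferential on $\tilde C$ with constant leading coefficient on the diagonal. Hence, for general $q$, the form $B(q,\cdot)/y$ is anti-invariant, has double poles without residues over $q$, and is holomorphic elsewhere. We set
$$F_a(q)=\int_aB(q,\cdot)/y,\qquad F_a\in H^0(C,L).$$
By Lemma \ref{DB},
\begin{equation}\label{ode}
D_pF_a=F_a(p)\,B(p,\cdot),\qquad\text{and so}\qquad\partial_{\xi_p}\int_bF_a/y=F_a(p)F_b(p).
\end{equation}

Let $H^{1,0}\subset H$ be the Hodge subspace, under Poincar\'e duality. If $a\in H^{1,0}$ is dual to $F/y$, the reciprocity law for differentials of the first and second kind gives $F_a=\kappa F$, with a universal constant $\kappa\neq0$. So $a\mapsto F_a$ is surjective, and its kernel $H_0$ is a complement of $H^{1,0}$. Up to the factor $\kappa$, this map is the projection of $H$ onto $H^{1,0}$ along $H_0$.

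On an integral curve of $\xi_p$, the equation $D_pF=F(p)B(p,\cdot)$ implies a linear system of ordinary differential equations for the coordinates of $F\in H^0(C,L)$. So a solution is determined by its initial value. By \eqref{ode}, it follows that $H_0$ is constant along the curve. By \eqref{Dv} the coordinates $v^1,\dots,v^g$ of $v$ are solutions too, so $v^i=F_{a_i}$ for some constant cycles $a_i\in H$. Since $\partial_{\xi_p}\tau_{ij}=v^i(p)v^j(p)$, the second equation in \eqref{ode} gives
$$\tau_{ij}=\text{const}+\int_{a_j}F_{a_i}/y .$$
The integral is a constant multiple of the intersection number of $a_j$ with the projection of $a_i$ onto $H^{1,0}$ along $H_0$. This is a rational function of $H^{1,0}$.
\qed

\subsection{Proof of the theorems}

\proof[Proof of Theorem \ref{second}]
Let $z\in Z$ be very general, with abelian variety $A_z$. By Lemma \ref{generic}, $A_z$ is Hodge generic. So is $P_z$, by Corollary \ref{dominant} and the same lemma, because the Jacobian and Prym loci have characteristic curves.

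Consider an integral curve of $\xi_p$ through $z$. By Proposition \ref{periods}, the arc $(\tau,\tau^+)$ lies on the graph of a rational map, which has dimension $\dim\A_{g^+}$. The matrix $\tau$ is not constant on this arc, so neither is $\tau^+$. The arc maps into the closure of the image of $Z$ in $\A_g\times\A_{g^+}$, which has dimension $d\leq\dim\A_g$. By Theorem \ref{AS} its image lies in a proper weakly special subvariety of the product.

If $A_z$ and $P_z$ were not isogenous, Goursat's lemma would show that the Hodge group of $A_z\times P_z$ is $Sp_{2g}\times Sp_{2g^+}$. Every proper weakly special subvariety through this point would then lie in a fibre of one of the two projections, a contradiction. So $A_z$ and $P_z$ are isogenous, and $g^+=g$. The scheme of isogenies between the two families has countably many components, so one of them dominates $Z$. By Corollary \ref{dominant} this proves the first assertion.

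For the second, we use the numbers $\rho_j$ of the pair $(T,\widehat\Gamma)$; formulas \eqref{rho} hold for every $g$. If \eqref{four} fails, then $\rho_0\geq2$ and $\rho_1\geq3$. Hence $d\geq2+3(g-3)+2+1=3g-4$.
\qed

\proof[Proof of Theorem \ref{main} and Corollary \ref{cor}]
The theorem follows from Proposition \ref{reduction} and Theorem \ref{second}. Isogenous loci have the same dimension, and isogenies preserve the rank one directions. So (1) follows from $\dim{\mathcal P}_{g,h}=2g-1+h$. In dimension $3g-3$ the only loci are ${\mathcal J}_g$ and ${\mathcal P}_{g,g-2}$, for which $C$ has genus $g$ and $g-2$ respectively. This gives (2). Finally, a surface as in (3) would contain a characteristic curve with $\rho_0\geq3$, and this is excluded by Proposition \ref{reduction}.
\qed

\begin{REM}
\begin{itemize}
\item Some bound on the dimension is necessary in Theorem \ref{main}. A general complete intersection of $g-2$ very ample divisors has a characteristic curve, namely a complete intersection of $g-2$ quadrics. We do not know the largest range in which the theorem holds.
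\item The algebraicity of $Z$ is necessary as well. Given any curve in $\proj^{g-1}$, a translate of the linear span of its squares is an analytic submanifold of the Siegel space with that curve of rank one directions at every point.
\end{itemize}
\end{REM}

\end{document}
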